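# Semiclassical asymptotics of orthogonal polynomials, the Szegő condition, and universality in matrix models with rough potentials

Claude

*Autonomous unpublished manuscript*

## Abstract

We obtain semiclassical asymptotics of the polynomials orthogonal with respect to $\exp(-NV(x))$, and of their norms and recursive coefficients, for a continuous potential $V$ with any finite number of cuts. Smoothness of $V$ is replaced by two integrability conditions: the equilibrium density belongs to $L^p$ for some $p>1$, and it satisfies Szegő's condition. The second condition cannot be weakened on the scale of integrability even for $V\in C^\infty$, and $p=1$ is not enough. Pointwise cosine and Airy formulae hold under local conditions, which are met at regular points if $V\in C^{3/2+\varepsilon}$. For the matrix model we prove that, wherever the equilibrium density behaves like a power, the scaling limit of correlations exists and depends only on the leading local behavior of the equilibrium problem. This covers bulk points, edges, and critical points of the support of every order. The main tool is Hörmander's $L^2$ estimate.

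## Contents

1. Introduction and formulation of the main theorem
2. Universality of the local distribution of eigenvalues
3. The outer Riemann-Hilbert problem and an extremal property
4. Proof of the main theorem: The trial polynomial
5. Proof of the main theorem: Pointwise asymptotics
6. Sharpness of the hypotheses

Appendix A. Three lemmas on subharmonic weights
Appendix B. Proof of Lemma 2.3
Appendix C. Proof of Lemma 4.2
Appendix D. Potentials with some smoothness

## 1. Introduction and formulation of the main theorem

The eigenvalue correlations of a unitary invariant matrix model are determinants built from the polynomials orthogonal with respect to $e^{-NV}$. Dyson's universality conjecture is therefore a question about these polynomials when the degree is comparable with $N$. Bleher and Its [BI] found their asymptotics for the double-well quartic potential. Deift, Kriecherbauer, McLaughlin, Venakides and Zhou [DKMVZ] treated all real analytic potentials. McLaughlin and Miller [MM] reached potentials with two Lipschitz derivatives and a regular equilibrium measure. These proofs move a Riemann-Hilbert problem off the real line, which requires smoothness along the whole support.

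For a fixed weight no smoothness is needed. By the theorems of Szegő and Widom [Wid], strong asymptotics hold as soon as the logarithm of the weight is integrable. We show that the semiclassical problem has a condition of the same form, placed on the *equilibrium density*.

Let $V$ be continuous on $\mathbb R$, with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Define the monic polynomials $P_n$ and the related quantities by
$$\int P_nP_le^{-NV}dx=h_n\delta_{nl},\qquad zP_n=P_{n+1}+Q_nP_n+R_nP_{n-1},\qquad \psi_n=h_n^{-1/2}P_ne^{-NV/2}.$$
We let $N\to\infty$ with $k=n-N$ bounded. Another ratio $\lambda=n/N$ is obtained by passing to $\lambda N$ and $V/\lambda$.

Let $\mu$ be the probability measure minimizing $\iint\log|x-y|^{-1}d\mu\,d\mu+\int V\,d\mu$, and let $S$ be its support. Put
$$g(z)=\int\log(z-x)\,d\mu(x),\qquad U=\operatorname{Re}g,\qquad\theta(x)=\pi N\mu([x,\infty)).$$
After a constant is added to $V$, the equilibrium conditions [ST, Chapter I] read
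$$\varphi:=V-2U\ge0\ \text{ on }\mathbb R,\qquad\varphi=0\ \text{ on }S.\tag{1.1}$$
Let $\omega$ be the unweighted equilibrium measure of $S$. Our hypotheses are:

- **(A)** $d\mu=\rho\,dx$ with $\rho\in L^p$ for some $p>1$.
- **(B)** $S$ is a finite union of intervals (bands), and $\varphi>0$ almost everywhere off $S$.
- **(C)** $\int_S\log\rho\,d\omega>-\infty$.

Condition (A) holds for every locally Lipschitz $V$ (Appendix D). All three hold for every convex $V$ (see [ST, Chapter IV]) and for every real analytic $V$, critical or not (see [DKM]).

Let $\sigma_3=\operatorname{diag}(1,-1)$. Let $M(z)$ be the $2\times2$ matrix function, analytic off $\mathbb R$, with at most fourth-root singularities at the endpoints of the bands, such that
$$M_+=M_-\begin{pmatrix}0&1\\-1&0\end{pmatrix}\text{ on }S,\qquad M_+=M_-e^{-2i\theta\sigma_3}\text{ on }\mathbb R\setminus S,\qquad M=(I+O(z^{-1}))z^{k\sigma_3}.\tag{1.2}$$
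It is explicit in theta functions (see Section 3). The function $W_n=M_{11}e^{Ng}=z^n+\varkappa_nz^{n-1}+\dots$ is analytic off $S$. Put
$$h_n^0=2\int_S|M_{11+}|^2dx,\qquad\psi_n^0=2(h_n^0)^{-1/2}\operatorname{Re}\big(M_{11+}e^{i\theta}\big)\,\mathbf 1_S .$$

Near a right endpoint $e$ of a band define $w(x)$, with the sign of $x-e$, by
$$\tfrac43w^{3/2}=\varphi(x)\quad(x>e),\qquad\tfrac43(-w)^{3/2}=2\pi\mu([x,e])\quad(x<e).$$
For $x>e$ we have $W_ne^{-NU}=a_n(x)(x-e)^{-1/4}+b_n(x)(x-e)^{1/4}$, where $a_n,b_n$ are analytic near $e$. Left endpoints are handled by reflection.

THEOREM 1.1. *Assume (A), (B), (C). Then*
$$h_n=h_n^0(1+o(1)),\qquad R_n=\frac{h_n^0}{h_{n-1}^0}+o(1),\qquad Q_n=\varkappa_n-\varkappa_{n+1}+o(1).\tag{1.3}$$
*Uniformly on compact subsets of $\mathbb C\setminus S$,*
$$P_n(z)=W_n(z)+o\big(e^{NU(z)}\big),\tag{1.4}$$
*and on the real line*
$$\|\psi_n-\psi_n^0\|_{L^2(\mathbb R)}\to0.\tag{1.5}$$
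*If on an open interval $\rho$ is positive and has modulus of continuity $\varpi(t)=o(1/|\log t|)$, then, locally uniformly on this interval,*
$$\psi_n(x)=\psi_n^0(x)+o(1).\tag{1.6}$$
*If $w\in C^{1,\alpha}$ near $e$ for some $\alpha>0$, and $w'(e)>0$, then, uniformly near $e$,*
$$\psi_n(x)=2\sqrt{\frac\pi{h_n^0}}\Big[a_n(x)\Big(\frac\xi{x-e}\Big)^{1/4}\mathrm{Ai}(\xi)-b_n(x)\Big(\frac{x-e}\xi\Big)^{1/4}\mathrm{Ai}'(\xi)\Big]+o\big(s^{-1/4}e^{-N\varphi/2}\big),\tag{1.7}$$
*where $\xi=N^{2/3}w(x)$ and $s=|x-e|+N^{-2/3}$.*

These formulae extend (1.14), (1.15), (1.17), (1.18) and (1.23) of [BI]. For $S=[\alpha,\beta]$, (1.3) gives $R_n\to(\beta-\alpha)^2/16$ and $Q_n\to(\alpha+\beta)/2$. Formula (1.6) applies wherever $\rho>0$ and $V$ is locally $C^{1+\varepsilon}$. Formula (1.7) applies at a square-root edge near which $V$ is $C^{3/2+\varepsilon}$ (Appendix D).

One might expect that for a smooth potential it is enough to have $\rho>0$ almost everywhere on $S$. This is false.

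THEOREM 1.2. (a) *Let $\Gamma\ge0$ be increasing, with $\Gamma(s)=o(s)$ as $s\to\infty$. There is $V\in C^\infty(\mathbb R)$ satisfying (A) and (B), with $S=[-1,1]$ and $\rho>0$ on $(-1,1)\setminus\{0\}$, such that*
$$\int\Gamma\big(\log^+(1/\rho)\big)\,d\omega<\infty\qquad\text{and}\qquad\limsup_{N\to\infty}h_N/h_N^0=\infty .$$
(b) *The same unboundedness occurs for a continuous $V$ which satisfies (B) and (C), with $\rho\in L^1$.*

The closest earlier result of Szegő type is Totik's theorem [Tot, Theorem 14.4], extended by Aptekarev, Denisov and Yattselev [ADY] and by Denisov and Yattselev [DY]. It concerns one interval, and requires the equilibrium density to lie between two powers of the distance to the endpoints. Levin and Lubinsky [LL3] obtain pointwise asymptotics inside one interval, for convex potentials with a Hölder derivative. Theorem 1.1 allows several cuts and a density with interior zeros and singularities. In (1.7) it lowers the smoothness required in [MM] from $C^{2,1}$ to $C^{3/2+\varepsilon}$, needed only near the edge.

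In other respects the earlier results say more. The errors in [BI], [DKMVZ] and [MM] come with rates, and ours do not. The papers [Tot], [ADY], [DY] allow the potential to depend on $N$ and admit an extra Szegő factor in the weight. We also leave open the exact condition between $L^1$ and $L^p$ in (A).

The reduction to a trial polynomial in Section 3 goes back to Bernstein, Szegő and Widom. Correcting approximate polynomials by Hörmander's estimate [Hör] is standard for Bergman kernels and planar orthogonal polynomials; see [Ber], [HW]. The new step is the construction of weights which make this estimate effective for a norm on the real line and a rough measure. Section 5 uses the Riemann-Hilbert problem of [FIK] and the $\bar\partial$ method of [MM].

The paper is organized as follows. Section 2 treats universality and is independent of Theorem 1.1. Sections 3 and 4 prove (1.3)–(1.5), Section 5 proves (1.6) and (1.7), and Section 6 proves Theorem 1.2. Auxiliary proofs are placed in the appendices. We write $U_\lambda(z)=\int\log|z-x|\,d\lambda(x)$, and $dA$ denotes area.

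## 2. Universality of the local distribution of eigenvalues

The correlation functions of the model $Z_N^{-1}e^{-N\operatorname{Tr}V(H)}dH$ are determinants of the kernel $K_N(x,y)=\sum_{j<N}\psi_j(x)\psi_j(y)$.

Let $\gamma>1-1/p$ and $c_\pm,d_\pm\ge0$, with $c_++c_->0$. We say that $x_0$ has *type* $(\gamma,c_\pm,d_\pm)$ if, as $r\to0+$,
$$\int_0^r|\rho(x_0\pm s)-c_\pm s^{\gamma-1}|^pds=o(r^{p(\gamma-1)+1}),\qquad\varphi(x_0\pm r)=(d_\pm+o(1))r^\gamma.\tag{2.1}$$
Necessarily $d_\pm=0$ when $c_\pm>0$. Since $p$ may be decreased, every $\gamma>0$ is allowed.

THEOREM 2.1. *Assume (A) only. Let $x_0$ have type $(\gamma,c_\pm,d_\pm)$, and put $\varepsilon=N^{-1/\gamma}$. Then $\varepsilon K_N(x_0+\varepsilon u,x_0+\varepsilon v)$ converges, locally uniformly in $u,v\in\mathbb R$, to a kernel which depends only on the type.*

The limit may thus be computed on any one example. The Gaussian model gives the following.

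COROLLARY 2.2. (a) *If $V$ is locally Lipschitz, then for $\mu$-almost every $x_0$,*
$$\frac1{N\rho(x_0)}K_N\Big(x_0+\frac u{N\rho(x_0)},\,x_0+\frac v{N\rho(x_0)}\Big)\to\frac{\sin\pi(u-v)}{\pi(u-v)}.$$
(b) *Assume (A). Let $\rho(e-r)\sim c\,r^{1/2}$ with $c>0$, let $\rho$ vanish immediately to the right of $e$, and let $\varphi(e+r)\sim\frac{4\pi c}3r^{3/2}$. Then, with $\kappa=(\pi cN)^{2/3}$,*
$$\frac1\kappa K_N\Big(e+\frac u\kappa,\,e+\frac v\kappa\Big)\to\frac{\mathrm{Ai}(u)\mathrm{Ai}'(v)-\mathrm{Ai}'(u)\mathrm{Ai}(v)}{u-v}.$$

For (a), take an $L^p$ Lebesgue point with $\rho(x_0)>0$. There $\varphi$ is Lipschitz (Appendix D) and vanishes on a set of density one, so (2.1) holds with $\gamma=1$. In the same way, the Painlevé kernels found for analytic potentials at $\gamma=3$ in [BI2], [CK] and at $\gamma=7/2$ in [CV] appear at every point of the corresponding type.

The sine kernel was known when $V$ is locally smooth [PS], or when $V'$ and $\rho$ are continuous near $x_0$ [LL1]; see [LL2] for convergence in measure. The Airy limit was known for regular potentials of class $C^{2,1}$ [MM], and of class $C^4$ for general $\beta$-ensembles [BEY]. Identifying the limit as the kernel of a space of entire functions follows Lubinsky [Lub]; compare [CW] for normal matrices.

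*Proof of Theorem 2.1.* Put
$$\Phi_N(\zeta)=NU(x_0+\varepsilon\zeta),\qquad\rho_N(u)=N\varepsilon\rho(x_0+\varepsilon u),\qquad\varphi_N(u)=N\varphi(x_0+\varepsilon u).$$
By (2.1), $\rho_N\to\nu=c_\pm|u|^{\gamma-1}$ in $L^p_{\rm loc}$, and $\varphi_N\to\varphi_\infty=d_\pm|u|^\gamma$ locally uniformly. Together with (A), it also gives
$$\|\rho_N\|_{L^p(-R,R)}\le CR^a\quad(R\ge1),\qquad a=\gamma-1+1/p.\tag{2.2}$$

Fix a subharmonic function $\Phi$, symmetric under conjugation, with $\Delta\Phi=2\pi\nu\,du$. The potential of $(\rho_N-\nu)\mathbf 1_{[-R,R]}$ tends to zero uniformly on $|\zeta|\le R$. Hence there are functions $H_N$, holomorphic in discs exhausting $\mathbb C$ and real on $\mathbb R$, with $\Phi_N-\operatorname{Re}H_N\to\Phi$ locally uniformly.

Give polynomials of degree less than $N$ the norm $\|P\|_N^2=\int|P|^2e^{-2\Phi_N-\varphi_N}du$. Let $\mathcal H$ consist of the entire functions $F$ for which $|F|e^{-\Phi}$ grows at most polynomially in $\mathbb C$ and
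$$\|F\|^2=\int|F|^2e^{-2\Phi-\varphi_\infty}du<\infty.$$
This space depends only on the type.

*1. An a priori bound.* We show that, for large $N$, $\|P\|_N\le1$ implies
$$|P|e^{-\Phi_N}\le C(1+|\zeta|)^{C}\quad\text{in }\mathbb C.\tag{2.3}$$
Let $E$ be the part of $\operatorname{supp}\rho_N$ where $|P|e^{-\Phi_N}>L(1+|u|)^A$. Since $\varphi_N=0$ there, $\int_E(1+|u|)^{2A}du\le L^{-2}$. Put $\lambda=\rho_N\mathbf 1_E$ and fix $p_1\in(1,p)$. By (2.2) and Hölder's inequality on dyadic blocks, we can fix $A$ and $L$ so that $\|(1+|u|)^2\lambda\|_{L^{p_1}}$ is as small as we wish. Then $\lambda$ has mass at most $1$, and $-C\le U_\lambda\le\log(1+|\zeta|)+C$.

Let $\lambda_0$ be the probability measure proportional to $\min(\rho_N,1)$ on $[-1,1]\setminus E$. Its density is bounded, so $U_{\lambda_0}=\log(1+|\zeta|)+O(1)$. The inequality
$$\log|P|\le\Phi_N-U_\lambda+(A+1)U_{\lambda_0}+C$$
holds on $\operatorname{supp}\rho_N\setminus E$. It therefore holds almost everywhere for the positive measure $\rho_N-\lambda+(A+1)\lambda_0$, whose mass exceeds $\deg P$. By the domination principle (Appendix A) it holds everywhere, and (2.3) follows.

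So the functions $Pe^{-H_N}$ with $\|P\|_N\le1$ form a normal family. By Fatou's lemma, their limits lie in the unit ball of $\mathcal H$.

*2. Approximation by polynomials.* The next lemma is proved in Appendix B.

LEMMA 2.3. *Let $F\in\mathcal H$ and $m>0$. There are entire functions $F_j$ with $|F_j|\le C_j(1+|\zeta|)^{-m}e^\Phi$ which converge to $F$ in norm and locally uniformly.*

Now fix $A\ge ap/(p-1)$ and $m>A+2$, and let $|F|\le C(1+|\zeta|)^{-m}e^\Phi$. Choose $R_0$ so that, for large $N$, there is a probability measure $\lambda_0$ on $[-R_0,R_0]$ with bounded density and $(A+1)\lambda_0\le\rho_N$. For $R\ge R_0$, with $k_s$ as in (A.1), put
$$\widetilde\Phi=\Phi_N-AU_{\lambda_0}+\int k_{4R}(\zeta-s)\,d\lambda_0(s).$$
This function is subharmonic, with $\Delta\widetilde\Phi\ge cR^{-2}$ on $|\zeta|\le2R$. Its last term lies between $0$ and $\log R+C$.

Let $T=\chi(\zeta/R)Fe^{H_N}$, where $\chi$ is a cutoff equal to $1$ on $|\zeta|\le1$ and supported in $|\zeta|\le2$. For large $N$, Lemma A.1 gives a solution of $\bar\partial f=\bar\partial T$ with
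$$\int|f|^2e^{-2\Phi_N}(1+|\zeta|)^{2A}dA\le CR^{2A+4-2m}.$$
Hence $P=T-f$ is a polynomial of degree less than $N$. By (2.2), Lemma A.2 applies to discs of radius comparable to $(1+|\zeta|)^{-ap/(p-1)}$. It shows that $\|f\|_N=O(R^{A+2-m})$, and that $fe^{-H_N}$ obeys the same bound on any fixed compact set. Also $\limsup_N\|T\|_N\le\|F\|$. Letting $N\to\infty$ and then $R\to\infty$, we obtain polynomials with $Pe^{-H_N}\to F$ and $\limsup\|P\|_N\le\|F\|$.

*3. Conclusion.* Let $\mathcal K_N(\zeta,\zeta')$ be the reproducing kernel for $\|\cdot\|_N$, multiplied by $\exp(-H_N(\zeta)-\overline{H_N(\zeta')})$. By its extremal property and Steps 1 and 2,
$$\mathcal K_N(\zeta,\zeta)\to\sup_{0\ne F\in\mathcal H}|F(\zeta)|^2/\|F\|^2\qquad\text{for all }\zeta\in\mathbb C.$$
The $\mathcal K_N$ are locally bounded and holomorphic in $(\zeta,\bar\zeta')$, and such a function is determined by its diagonal. So they converge locally uniformly to a limit determined by $\mathcal H$. The kernel in the theorem is $\mathcal K_N(u,v)$ times the values of $e^{H_N-\Phi_N-\varphi_N/2}$ at $u$ and $v$. This factor tends to $e^{-\Phi-\varphi_\infty/2}$. Theorem 2.1 is proved.

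## 3. The outer Riemann-Hilbert problem and an extremal property

Consider (1.2) with $k=0$, with arbitrary real constants in place of $\theta$ on the bounded gaps, and with no jump on the unbounded ones. This problem has a unique solution $M^0$. It satisfies $\det M^0=1$ and
$$|M^0(z)|\le C\big(1+\operatorname{dist}(z,\partial S)^{-1/4}\big),\tag{3.1}$$
uniformly in the constants; see [DKMVZ, Section 4] and [KM]. Let $g_0=\int\log(z-x)\,d\omega(x)$ and $\ell=\log\operatorname{cap}S$. Taking the constants $\theta(x)+\pi k\,\omega([x,\infty))$ gives
$$M=e^{k\ell\sigma_3}M^0e^{k(g_0-\ell)\sigma_3}.$$
So $M$ obeys (3.1) on bounded sets.

By uniqueness, $M_{11}(\bar z)=\overline{M_{11}(z)}$. On $S$ we have $M_{12\pm}=\pm M_{11\mp}$. Together with $\det M=1$, this gives $h_n^0\asymp1$. The jump relation continues $M$ analytically through the open bands, so the boundary values $M_\pm$ form a precompact family in $L^2(S)$.

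Since $\rho>0$ almost everywhere on $S$, the substitution $y=\mu([x,\infty))$ and the Riemann-Lebesgue lemma give
$$\int_Sa\,e^{\pm2i\theta}dx\to0\quad\text{uniformly for }a\text{ in compact subsets of }L^1(S).\tag{3.2}$$

Write $W=W_n$, and let $\|\cdot\|$ be the norm of $L^2(e^{-NV}dx)$. Put $P_n^0=W_++W_-$ on $S$ and $P_n^0=0$ off $S$. By (3.2), $\|P_n^0\|^2=h_n^0+o(1)$.

The function $\widehat W=M_{12}e^{-Ng}$ is analytic off $S$ and is $O(z^{-n-1})$. Its jump on $S$ is $P_n^0e^{-NV}$. If $P$ is monic of degree $n$, then $(P-W)\widehat W=O(z^{-2})$, so the integral of its jump vanishes. Thus
$$\int_SPP_n^0e^{-NV}dx=\int_S(W_+\widehat W_+-W_-\widehat W_-)\,dx=h_n^0 .$$
Consequently $\|P-P_n^0\|^2=\|P\|^2-2h_n^0+\|P_n^0\|^2$, and $P_n$ is the monic polynomial nearest to $P_n^0$. In Section 4 we construct monic polynomials with $\|P-P_n^0\|\to0$. It follows that
$$\|P_n-P_n^0\|\to0.\tag{3.3}$$
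This gives (1.5) and the formulae for $h_n$ and $R_n=h_n/h_{n-1}$.

Put $f=P_ne^{-Ng}$. For $i=1,2$, the function $(f-M_{11})M_{i2}$ is analytic off $S$ and vanishes at infinity, so it is the Cauchy integral of its jump. By (3.3),
$$(f-M_{11})_\pm=M_{11\mp}e^{\mp2i\theta}+o(1)\quad\text{in }L^2(S).$$
By (3.2), the Cauchy integral tends to zero locally uniformly off $S$. It is also $O(1/\operatorname{dist}(z,S))$. Since $\det M=1$, we obtain (1.4), and
$$|f(z)|\le C|\operatorname{Im}z|^{-2}\quad\text{on bounded sets}.\tag{3.4}$$
Finally, $P_n/W\to1$ on a large circle. So the coefficient of $z^{n-1}$ in $P_n$ is $\varkappa_n+o(1)$, which gives the formula for $Q_n$.

## 4. Proof of the main theorem: The trial polynomial

PROPOSITION 4.1. *Under (A), (B), (C) there are monic polynomials $P$ of degree $n$ with $\|P-P_n^0\|\to0$.*

We may assume $p\le2$. Put $m=2/(p-1)$ and $\Phi=NU$. Let $K$ be a large parameter; we let first $N\to\infty$ and then $K\to\infty$. Constants implied by $\lesssim$ are independent of both, while $C_K$ may depend on $K$.

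For a band $[c-r,c+r]$ we use the coordinate
$$z=c-r\cos\vartheta,\qquad\vartheta=t+i\tau .$$
Even $2\pi$-periodic functions of $\vartheta$ are functions of $z$. The half-strip $0<t<\pi$, $\tau>0$ corresponds to the upper half-plane. Each construction below is made for every band, and we omit the index of the band.

Near $\tau=0$ we have $\Delta\Phi=2\pi N\sigma(t)\,dt$, where $\sigma(t)=r\rho(z(t))|\sin t|$ belongs to $L^p$. Let ${}^*$ denote the Hardy-Littlewood maximal function on $\mathbb R$, and put
$$b(t)=\log^+\frac1{\sigma(t)}+\log\frac1{|\sin t|}+\log^+(\rho^p)^*(z(t)).$$
By (C) and the weak type inequality, $b$ is integrable over a period.

*The local scale.* Call an interval $I$ *exceptional* if $|I|\ge K/N$ and the mean of $b$ over $I$ exceeds $\frac1{20}\log(N|I|)$. Put
$$\delta(t)=\max\Big\{\frac KN,\ \sup_{I\text{ exceptional}}\big(|I|-\operatorname{dist}(t,I)\big)\Big\},\qquad d(t)=N\delta(t).$$
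The function $\delta$ is even, periodic and $1$-Lipschitz, and $\max\delta\to0$ as $N\to\infty$. By construction,
$$\frac1{|I|}\int_Ib\le\frac1{20}\log(N|I|)\qquad\text{if }t\in I\text{ and }|I|>\delta(t).\tag{4.1}$$
Applying this to $I=[t-\delta,t+\delta]$, we get
$$|\sin t|+\delta\ge(2d)^{-1/20},\qquad\int_{|x-z(t)|<\delta}\rho^p\,dx\lesssim\delta d.\tag{4.2}$$

LEMMA 4.2. *For large $K$ and $N$ there exist, for each band, an even function $\Lambda\ge0$, harmonic in the complement of the band in $\overline{\mathbb C}$, and there exists a continuous subharmonic function $\widetilde\Phi$, such that:*

(a) *$\Lambda(\infty)+\int_0^\pi\log(d/K)\,dt\le\eta(K)$, where $\eta(K)\to0$ as $K\to\infty$;*

(b) *$\frac12\log(d/K)-C\le\Lambda\le2\log d+C$ for $|\tau|\le\delta(t)/2$;*

(c) *$\widetilde\Phi=nU-m\sum\Lambda+O(1)$ in $\mathbb C$, the sum being over the bands;*

(d) *$\Delta\widetilde\Phi\ge\delta(t)^{-2}$ for $|\tau|\le\delta(t)/8$, in the coordinate $\vartheta$.*

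The proof is in Appendix C. By (a) and Harnack's inequality, each $\Lambda$ is bounded near the other bands. The weight $\widetilde\Phi$ converts area estimates into estimates on the line.

LEMMA 4.3. *For smooth $u$,*
$$\|u\|^2\lesssim K^mN\int|u|^2e^{-2\widetilde\Phi}dA+N^{-1}\int|\bar\partial u|^2e^{-2nU}dA .$$

*Proof.* By (1.1) and the growth of $V$, we have $e^{-NV}\lesssim e^{-2nU}$. Divide $\mathbb R$ into intervals of length $1/N$. If an interval is farther than $4/N$ from $S$, apply Lemma A.2 to it and use $\widetilde\Phi\le nU+C$.

Otherwise let $z(t)$ be a nearest point of $S$. The image of $\{|\vartheta-t|<\delta/4\}$ contains the disc about $z(t)$ of radius $c\delta(|\sin t|+\delta)$. By (4.2), this radius exceeds $10/N$ for large $K$. So $e^{-2nU}\lesssim(K/d)^me^{-2\widetilde\Phi}$ on $|z-z(t)|<10/N$, by Lemma 4.2.

Subdivide the interval into pieces of length $l\asymp N^{-1}d^{-m}$. By (4.2), the quantity $l^{1-1/p}\|n\rho\|_{L^p}$ near each piece is $\lesssim(Nl)^{1-1/p}d^{2/p}\lesssim1$. So Lemma A.2 applies, and $l^{-1}(K/d)^m\lesssim K^mN$. The discs used have bounded overlap, and summation proves the lemma.

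*The damping factor.* Put $\varepsilon=K/(16N)$ and $m'=10m+12$. Let $\mathcal P(\vartheta)$ be holomorphic and periodic in $\tau>0$, with real part $\Lambda$, and real at $i\infty$. Let $B$ be the product over the bands of $\exp(-m'\mathcal P(\vartheta+2i\varepsilon))$.

Then $B$ is holomorphic in $\overline{\mathbb C}\setminus S$, with $|B|\le1$ and $B(\bar z)=\overline{B(z)}$. As a function of $\vartheta$ it continues from $\tau>0$ to $\tau\ge-\varepsilon$, where it is still bounded by $1$. By Lemma 4.2,
$$|B|\lesssim(K/d)^{m'/2}\quad(|\tau|\le\varepsilon),\qquad\int|B_+-1|^2d\omega\le2(1-B(\infty))\lesssim\eta(K).\tag{4.3}$$

*Local continuation of $W$.* Let $t_j=j\varepsilon$. Call $j$ *good* if $d(t_j)\le K^2$, and *bad* otherwise. For good $j$ put
$$I_j=\{|t-t_j|\le4K^2/N\},\qquad\sigma_j=\frac1{|I_j|}\int_{I_j}\sigma,\qquad e_j^p=\frac1{|I_j|}\int_{I_j}|\sigma-\sigma_j|^p .$$
For bad $j$ put $e_j=0$. By (4.1), for good $j$ the mean of $b$ over $I_j$ is at most $\frac12\log K$. Hence
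$$\sigma_j\ge K^{-1/2},\qquad|\sin t|\gtrsim K^{-1/2}\text{ on }I_j,\qquad e_j\le C_K .$$
In particular, all $j$ with $t_j$ near $0$ or $\pi$ are bad. Since translation is continuous in $L^p$,
$$\sum_j\varepsilon e_j^2\to0\qquad(N\to\infty,\ K\text{ fixed}).\tag{4.4}$$

For good $j$ and $\tau>0$ let
$$\Pi_j(\vartheta)=N\int_{I_j}\log(\vartheta-s)(\sigma(s)-\sigma_j)\,ds .$$
The density has mean zero, so we may replace $\vartheta-s$ by $N(\vartheta-s)$. Hölder's inequality then gives $|\Pi_j|\le C_Ke_j$ in the upper half of the disc with diameter $I_j$.

Extend $\operatorname{Re}\Pi_j$ evenly in $\tau$. The function $\Phi-\operatorname{Re}\Pi_j-\pi N\sigma_j|\tau|$ is harmonic in the disc. So $Ng-\Pi_j$ continues from $\tau>0$ to a holomorphic function $H_j$ in the disc, with
$$\operatorname{Re}H_j=\Phi-\operatorname{Re}\Pi_j+\pi N\sigma_j(\tau-|\tau|).$$
Put $X_j=M_{11}e^{H_j}$, where $M_{11}$ is continued from $\tau>0$. For $|\vartheta-t_j|\le2\varepsilon$ we have
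$$X_j=W(1+O(C_Ke_j))\quad(\tau\ge0),\qquad|X_j|e^{-\Phi}\lesssim K^{1/4}e^{\pi N\sigma_j(\tau-|\tau|)}+C_Ke_j.\tag{4.5}$$

If $j+1$ is also good, then $|\sigma_j-\sigma_{j+1}|\lesssim e_j+e_{j+1}$. So $H_j-H_{j+1}$ is $O(C_K(e_j+e_{j+1}))$ above the axis, and so is its real part below the axis. By the Borel-Carathéodory inequality,
$$|X_j-X_{j+1}|e^{-\Phi}\le C_K(e_j+e_{j+1})\qquad(|\vartheta-t_j|\le2\varepsilon).\tag{4.6}$$

*The approximate polynomial.* Put $T_j=0$ for bad $j$. For good $j$ define the holomorphic function
$$T_j(\vartheta)=B(\vartheta)X_j(\vartheta)+\overline{B(\bar\vartheta)X_j(\bar\vartheta)}.$$
Let $\chi_j(t)$ be a smooth partition of unity, with $\chi_j$ supported in $|t-t_j|<\varepsilon$. Let $\chi(\tau)$ equal $1$ for $\tau\le\varepsilon/2$ and $0$ for $\tau\ge\varepsilon$. Take all their derivatives to be $O(1/\varepsilon)$. For $0\le t\le\pi$ and $0\le\tau\le\varepsilon$ put
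$$T=(1-\chi)BW+\chi\sum_j\chi_jT_j .$$
Put $T=BW$ in the rest of the closed upper half-plane, and $T(\bar z)=\overline{T(z)}$. Then $T$ is smooth in $\mathbb C$.

Let $Y_j$ be the maximum of $\varepsilon|\partial_{\bar\vartheta}T|e^{-\Phi}$ on $[t_j,t_{j+1}]\times[0,\varepsilon]$, and let $d_j=d(t_j)$. On this rectangle $d\asymp d_j$, and $\partial_{\bar\vartheta}T$ is controlled by $T_j-T_{j+1}$ and, for $\tau\ge\varepsilon/2$, by $T_j-BW$ and $T_{j+1}-BW$.

If both $j$ and $j+1$ are good, (4.5) and (4.6) give
$$Y_j\lesssim K^{1/4}e^{-\sqrt K/8}+C_K(e_j+e_{j+1}).$$
Otherwise $d\ge K^2/2$ on the rectangle, so $|B|\lesssim d^{-m'/4}$. For $\tau\ge\varepsilon/2$, (3.1) and (4.2) give $|W|e^{-\Phi}\lesssim|\sin\vartheta|^{-1/2}\lesssim d$. Hence
$$Y_j\lesssim d_j^{\,1-m'/4}+C_K(e_j+e_{j+1}),$$
where the last term occurs only if $d_j\le2K^2$. By (4.4) and the choice of $m'$,
$$\limsup_{N\to\infty}\sum_j\varepsilon\,d_j^{\,5m+2}Y_j^2\lesssim K^{-4}.\tag{4.7}$$

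*The correction.* By Lemmas A.1 and 4.2, there is a solution of $\bar\partial u=\bar\partial T$ with
$$\int|u|^2e^{-2\widetilde\Phi}dA\lesssim\int\delta^2d^{4m}|\partial_{\bar\vartheta}T|^2e^{-2\Phi}\,dt\,d\tau\lesssim N^{-2}\sum_jd_j^{\,4m+2}Y_j^2 .$$
Here we used that $|\bar\partial T|^2/\Delta\widetilde\Phi$ is conformally invariant and that $|dz/d\vartheta|\lesssim1$. By Lemma 4.3 and (4.7), $\limsup_N\|u\|^2\lesssim K^{-4}$.

At infinity $\widetilde\Phi=n\log|z|+O(1)$, so $u=O(z^{n-2})$. Therefore $T-u$ is a polynomial of degree $n$, with leading coefficient $B(\infty)=1-O(\eta(K))$.

It remains to compare $T$ with $P_n^0$. On $\mathbb R\setminus S$ we have $|T|\le|W|$, and
$$\int_{\mathbb R\setminus S}|W|^2e^{-NV}dx=\int_{\mathbb R\setminus S}|M_{11}|^2e^{-N\varphi}dx\to0$$
by (B) and dominated convergence. On $S$, for $t_j\le t\le t_{j+1}$, (4.5) gives
$$|T-P_n^0|e^{-\Phi}\lesssim|M_{11+}|\big(|B_+-1|+\mathbf 1_{\{d\ge K^2/2\}}+C_K(e_j+e_{j+1})\big).$$
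Also $|M_{11+}|^2dx\lesssim dt\asymp d\omega$. So (4.3), (4.4) and Lemma 4.2(a) yield $\limsup_N\|T-P_n^0\|^2\lesssim\eta(K)$.

Take $P=(T-u)/B(\infty)$ and let $K\to\infty$. This proves Proposition 4.1, and with it (1.3)–(1.5).

## 5. Proof of the main theorem: Pointwise asymptotics

Let $\mathcal Ca(z)=\frac1{2\pi i}\int\frac{a(x)}{x-z}dx$. Consider the row vector $Y=(f,q)$, where $f=P_ne^{-Ng}$ and $q=e^{Ng}\mathcal C(P_ne^{-NV})$. Near the points under consideration $V$ is Hölder continuous. So $Y$ has continuous boundary values there, and
$$Y_+=Y_-\begin{pmatrix}e^{-2i\theta}&e^{-N\varphi}\\0&e^{2i\theta}\end{pmatrix}.\tag{5.1}$$
The first lemma makes the problem local.

LEMMA 5.1. *Let $D$ be a small disc centered at such a point. Let $Z$ be a matrix function, analytic in $D\setminus\mathbb R$, with continuous boundary values and the jump (5.1). Suppose that $\det Z\to1$ uniformly, that $Z=O(|\operatorname{Im}z|^{-1})$, and that $Z-M\to0$ locally uniformly off $\mathbb R$. Then $Y=((1,0)+o(1))Z$ locally uniformly in $D$.*

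*Proof.* The function $f$ has no zeros off $\mathbb R$, and by (1.4) it is bounded below on a large circle. So (3.4) and Harnack's inequality give $|f|\ge\exp(-C|\operatorname{Im}z|^{-2})$ on bounded sets.

By orthogonality, $fq=\mathcal C(P_n^2e^{-NV})$. By (1.2), $M_{11}M_{12}=\mathcal C(2|M_{11+}|^2\mathbf 1_S)$. Hence (3.2) and (3.3) give $fq-M_{11}M_{12}\to0$, and so $q-M_{12}\to0$, locally uniformly off $\mathbb R$.

Thus $YZ^{-1}$ is holomorphic in $D$, tends to $(1,0)$ off $\mathbb R$, and is bounded by $\exp(C|\operatorname{Im}z|^{-2})$. By Levinson's theorem [Koo, Section VII.D.7], holomorphic functions with this bound form a normal family. The lemma follows.

LEMMA 5.2. *Let $D$ be centered at $0$, and let $s(z)$ be either $1$ or $|z|+N^{-2/3}$. Suppose that $\det Z_0=1$ and that*
$$\Xi:=(\bar\partial Z_0)Z_0^{-1}=s^{-\sigma_3/4}O(\Theta)s^{\sigma_3/4}\quad\text{in }D\setminus\mathbb R,$$
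*where $\Theta\in L^r(D)$ for some $r>2$ and*
$$\sup_z\int_D\frac{\Theta(\zeta)}{|\zeta-z|}\,dA(\zeta)\to0.\tag{5.2}$$
*Then there is a continuous $X=I+o(1)\operatorname{diag}(1,s^{-1/2})$, with $\det X=1+o(1)$, such that $XZ_0$ is analytic off $\mathbb R$.*

*Proof.* Solve
$$X(z)=I-\frac1\pi\int_D\frac{X(\zeta)\Xi(\zeta)}{z-\zeta}\,dA(\zeta)$$
in the norm $\sup|X\operatorname{diag}(1,s^{1/2})|$. Since $(s(z)/s(\zeta))^{1/2}\le2+|z-\zeta|/|\zeta|$, condition (5.2) shows that the integral operator has norm $o(1)$. The solution satisfies $\bar\partial X=-X\Xi$. As $\operatorname{tr}\Xi=0$, the function $\det X$ is holomorphic. The maximum principle gives $\det X=1+o(1)$.

We extend a real $C^1$ function $h$ to the complex plane by Dyn'kin's device,
$$h(x+iy)=\int h(x+yv)\big(\chi(v)-i\chi'(v)\big)\,dv,$$
where $\chi\ge0$ is an even bump function of integral $1$. Then $\operatorname{Im}h=y\int h'(x+yv)\chi(v)\,dv$. Moreover, $|\bar\partial h|$ is bounded by a constant times the modulus of continuity of $h'$ at $|y|$, because $\int(1+iv)(\chi-i\chi')\,dv=0$.

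*The bulk.* Extend $\theta$ in this way, and put
$$Z_0=M\begin{pmatrix}1&0\\\pm e^{\mp2i\theta}&1\end{pmatrix}\qquad\text{for }\pm y>0 .$$
This function has the jump (5.1), and $Z_0-M\to0$ off $\mathbb R$. Lemma 5.2 applies with $s=1$ and $\Theta=N\varpi(|y|)e^{-cN|y|}$. Indeed, the integral in (5.2) is $O(\varpi(1/N)\log N)$.

Lemma 5.1 with $Z=XZ_0$ gives $f_+=M_{11+}+M_{11-}e^{-2i\theta}+o(1)$. Since $P_ne^{-NV/2}=f_+e^{i\theta}$ on $S$, this is (1.6).

*The edge.* Take $e=0$. Multiply $Y$ and $M$ on the right by $e^{\pm i\theta(0)\sigma_3}$ for $\pm y>0$. This replaces $\theta$ by $\theta-\theta(0)$ in the jumps and does not affect Lemma 5.1. Now
$$M=E(z)z^{-\sigma_3/4}L_0,\qquad L_0=\frac1{\sqrt2}\begin{pmatrix}1&i\\i&1\end{pmatrix},$$
where $E$ is holomorphic and uniformly bounded, with $\det E=1$, $E_{11}=\sqrt2a_n$ and $iE_{12}=\sqrt2b_n$.

Let $A_\pm(\xi)=e^{\mp\pi i/6}\mathrm{Ai}(e^{\mp2\pi i/3}\xi)$. For $\pm\operatorname{Im}\xi>0$ put
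$$\mathcal A(\xi)=\sqrt{2\pi}\begin{pmatrix}\mathrm{Ai}&iA_\pm\\-i\mathrm{Ai}'&A_\pm'\end{pmatrix}e^{\frac23\xi^{3/2}\sigma_3},\qquad\mathcal B(\xi)=\xi^{\sigma_3/4}\mathcal A(\xi).$$
Then $\det\mathcal A=1$. By the Airy asymptotics, $\mathcal B\to L_0$ along nonreal rays. For $|\xi|\ge1$ the function $\mathcal B$ is bounded, and
$$\mathcal B'=O\big(|\xi|^{-5/2}+|\xi|^{1/2}e^{-c|\xi|^{1/2}|\operatorname{Im}\xi|}\big).$$

Extend $w$ as above. In a small disc we have $|w|\asymp|z|$, $\operatorname{Im}w\asymp y$ and $|\bar\partial w|\lesssim|y|^\alpha$. Put
$$\xi=N^{2/3}w(z),\qquad Z_0=z^{-\sigma_3/4}\mathcal B(\xi),\qquad s=|z|+N^{-2/3}.$$
Since $iA_+-iA_-=\mathrm{Ai}$, the definition of $w$ shows that $Z_0$ has the jump (5.1). For $|\xi|\le1$ we have $Z_0=N^{\sigma_3/6}(w/z)^{\sigma_3/4}\mathcal A(\xi)$. Hence $Z_0=s^{-\sigma_3/4}O(1)$, and $\Xi$ has the form required in Lemma 5.2, with
$$\Theta=\frac{|y|^\alpha}{|z|(1+|\xi|)^{3/2}}+|y|^\alpha Ns^{1/2}e^{-cN|y|s^{1/2}}.$$

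The first term tends to zero in $L^r$ for some $r>2$, by dominated convergence. The second is $N^{-2\alpha/3}$ times a function which is $O(N)$ and has bounded integrals over vertical lines. So it contributes $O(N^{-2\alpha/3}\log N)$ to (5.2). Thus (5.2) holds.

Lemma 5.1 with $Z=EXZ_0$ gives $f=(EZ_0)_{11}+o(s^{-1/4})$. On the real line, $P_ne^{-NV/2}=f_+\exp(-\frac23\xi_+^{3/2})$, and (1.7) follows. Theorem 1.1 is proved.

## 6. Sharpness of the hypotheses

Near a narrow peak of $N\mu$ of mass $3/4$, the weight resembles $|x-a|^{-3/2}$. A polynomial of moderate norm must therefore spend a whole zero at the peak. Many such peaks create a deficit of zeros, which raises $h_N$. Below, $\eta>0$ is a small absolute constant.

LEMMA 6.1. *Let $S=[-1,1]$. Suppose that along a sequence of values of $N$ we are given intervals $[x_N-\varepsilon,x_N+\varepsilon]\subset[-\frac12,\frac12]$, integers $m\to\infty$ and numbers $L\to\infty$, with $\varepsilon m\ge L$. Suppose that, in the variable $\zeta=(x-x_N)/\varepsilon$, the measure $N\mu$ on $[-1,1]$ is the sum of a density which is uniformly $o(m)$ and of measures $\frac34\beta_j$, $1\le j\le m$. Here $\beta_j$ is a probability measure on the interval of length $e^{-Lm}$ centered at $\eta j/m$. Then $h_N\to\infty$ along the sequence.*

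*Proof.* Put $X=h_N^{1/2}$ and $f=P_Ne^{-Ng}$. Then $f$ is analytic off $S$, $f(\infty)=1$ and $\int_S|f|^2dx\le X^2$. The standard $H^2$ estimate gives $|f|\lesssim X|\operatorname{Im}z|^{-1/2}$ near $[-\frac12,\frac12]$. Note that $1/\varepsilon\le m$.

Removing the harmonic part of $NU$, we obtain a holomorphic function $F$ with
$$|f|=|F|\exp\Big(-\tfrac34\sum_jU_{\beta_j}+o(m)\Big)\qquad(|\zeta|\le\tfrac12).$$
All the $U_{\beta_j}$ are negative in this disc. Hence $\int_{|\zeta|=1/2}|F||d\zeta|\le Xe^{o(m)}$.

On the $j$-th interval, $U_{\beta_j}\le-Lm$. This interval contains a point $\xi_j$ where $|f|\le X\varepsilon^{-1/2}e^{Lm/2}$. So $|F(\xi_j)|\le Xe^{-Lm/4+o(m)}$.

Apply Hermite's interpolation formula with the nodes $\xi_j$ and the contour $|\zeta|=1/2$. Since $|\xi_i-\xi_j|\ge\eta|i-j|/(2m)$, we obtain for $2\eta\le\zeta\le3\eta$
$$|f|\le Xe^{o(m)}(2/\eta)^{3m/4}\big[(12\eta)^m+C_\eta^me^{-Lm/4}\big]\le Xe^{-m},$$
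provided that $\eta$ is small and $N$ is large.

The corresponding interval in $x$ has $\omega$-measure at least $\eta\varepsilon/\pi$. On the rest of $S$ we use $\int\log^+(|f|/X)\,d\omega\le C$, which follows from $\int_S|f|^2dx\le X^2$. By subharmonicity,
$$0\le\int\log|f|\,d\omega\le\log X-\eta\varepsilon m/\pi+C .$$
Thus $\log X\ge\eta L/\pi-C$, and the lemma is proved.

*Proof of Theorem 1.2.* Let $\rho_{sc}=\frac2\pi\sqrt{1-x^2}$, the equilibrium density for $2x^2$. We construct probability densities $\rho$ on $[-1,1]$ which coincide with $\rho_{sc}$ near $\pm1$, and put
$$V=2x^2+2U_{\rho-\rho_{sc}}+\text{const}.$$
Then $\varphi$ is the same as for $2x^2$. So $\rho$ is the equilibrium density of $V$, and (B) holds. Since $h_N^0\asymp1$, it suffices to meet the hypotheses of Lemma 6.1.

At stage $i$ we take $L=i$ and $x_{N_i}=4\varepsilon_i$, and we use smooth peaks of one fixed shape. The total mass is normalized by adjusting the background density away from $0$ and $\pm1$.

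(a) Choose $m_i$ increasing rapidly, and put $\varepsilon_i=i/m_i$ and $N_i=\lceil e^{i^2m_i}\rceil$. Start with a smooth density which equals $\exp(-|x|^{-1/2})$ near $0$ and is positive elsewhere in $(-1,1)$. With a cutoff supported in $[2\varepsilon_i,6\varepsilon_i]$, change it to $1/N_i$ on $[3\varepsilon_i,5\varepsilon_i]$. Then add the $m_i$ peaks.

The $r$-th derivative of the $i$-th modification is bounded by
$$C_r\Big(\varepsilon_i^{-C_r}e^{-(6\varepsilon_i)^{-1/2}}+N_i^{-1}(\varepsilon_ie^{-im_i})^{-r-1}\Big),$$
which tends to zero. So $\rho-\rho_{sc}$ and $V$ are $C^\infty$. Moreover,
$$\int\Gamma\big(\log^+(1/\rho)\big)\,d\omega\lesssim1+\sum_i\varepsilon_i\Gamma(\log N_i).$$
Since $\Gamma(s)=o(s)$, the sum is finite if the $m_i$ are large enough.

(b) Choose integers $n_i$ increasing rapidly, and put $N_i=n_i^2$, $m_i=in_i$ and $\varepsilon_i=1/n_i$. Add the peaks to a smooth background which is positive on $(-1,1)$. In the variable $\zeta$, the background has density $O(n_i)=o(m_i)$.

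The potential of the $i$-th group of peaks is continuous, and it is $O((i^2+i\log m_i)/n_i)$ on bounded sets. These bounds are summable, so $V$ is continuous. Condition (C) is clear. Theorem 1.2 is proved.

## Appendix A. Three lemmas on subharmonic weights

We use the *domination principle* [ST, Theorem II.3.2] in the following form. Let $\lambda,\lambda'$ be positive measures with compact support. Suppose that $\lambda$ has finite energy and mass at least that of $\lambda'$. If $U_{\lambda'}\le U_\lambda+c$ holds $\lambda$-almost everywhere, then it holds in $\mathbb C$.

LEMMA A.1 (Hörmander). *Let $\Phi$ be continuous in $\mathbb C$, with $\Delta\Phi\ge\kappa\,dA$ and $\kappa\ge0$. Then $\bar\partial u=f$ has a solution with*
$$\int|u|^2e^{-2\Phi}dA\le2\int|f|^2\kappa^{-1}e^{-2\Phi}dA,$$
*provided that the right side is finite.*

*Proof.* For smooth $\Phi$ and a test function $a$, integration by parts gives
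$$\int|a|^2e^{2\Phi}\Delta\Phi\le2\int|\bar\partial a|^2e^{2\Phi}dA.$$
By mollification this persists for continuous subharmonic $\Phi$. Apply the Hahn-Banach theorem to the functional $\bar\partial a\mapsto-\int fa\,dA$.

LEMMA A.2. *Let $D$ be a disc of radius $2r$, and $D'$ the concentric disc of radius $r$. Suppose that $\Delta\Phi=2\pi\lambda(x)\,dx$ in $D$, with $r^{1-1/p}\|\lambda\|_{L^p(D\cap\mathbb R)}\le C_0$. Then, with $C=C(p,C_0)$,*
$$\int_{D'\cap\mathbb R}|u|^2e^{-2\Phi}dx\le C\int_D\big(r^{-1}|u|^2+r|\bar\partial u|^2\big)e^{-2\Phi}dA .$$
*If $u$ is holomorphic, then $|u|^2e^{-2\Phi}\le Cr^{-2}\int_D|u|^2e^{-2\Phi}dA$ on $D'$.*

*Proof.* By Hölder's inequality, $\int_{D\cap\mathbb R}\log(|z-x|/r)\lambda(x)\,dx$ is bounded in $D$. So $\Phi=\operatorname{Re}H+O(1)$ with $H$ holomorphic. Passing to $ue^{-H}$ and scaling, we may take $\Phi=0$ and $r=1$. For a cutoff $\chi$ we have $\|\nabla(\chi u)\|_2=2\|\bar\partial(\chi u)\|_2$. The claims now follow from the Sobolev trace theorem and the mean value property.

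For $s>0$ put
$$k_s(z)=\Big(\log\frac s{|z|}-\frac12+\frac{|z|^2}{2s^2}\Big)\mathbf 1_{\{|z|<s\}}.\tag{A.1}$$
Then $k_s\ge0$, and $\Delta k_s$ equals $2s^{-2}\mathbf 1_{\{|z|<s\}}dA$ minus a point mass $2\pi$ at the origin. Given a positive $1$-Lipschitz function $\delta$ on $\mathbb R$, a function $0\le a\le1$ and a number $0<\lambda\le\frac12$, put
$$\Psi_{a,\lambda}(z)=\int k_{\lambda\delta(s)}(z-s)\frac{a(s)}{\delta(s)}\,ds,\qquad z=t+i\tau .$$

LEMMA A.3. *The function $\Psi_{a,\lambda}$ is continuous and bounded by an absolute constant, and*
$$\Delta\Psi_{a,\lambda}=\kappa_{a,\lambda}\,dA-2\pi a\delta^{-1}dt,\qquad\kappa_{a,\lambda}\ge0 .$$
*Moreover, $\kappa_{1,1/16}\le C\delta(t)^{-2}\mathbf 1_{\{|\tau|\le\delta(t)/8\}}$, and*
$$\kappa_{a,1/2}\ge c\,\delta(t)^{-3}\int_{|s-t|<\delta(t)/4}a(s)\,ds\qquad\text{for }|\tau|\le\delta(t)/8 .$$

*Proof.* We have $\kappa_{a,\lambda}=2\lambda^{-2}\int_{|z-s|<\lambda\delta(s)}a\delta^{-3}ds$. Every contributing $s$ satisfies $\frac23\delta(t)\le\delta(s)\le2\delta(t)$. This gives the upper bounds. If $\lambda=\frac12$ and $|\tau|\le\delta(t)/8$, then every $s$ with $|s-t|<\delta(t)/4$ contributes. This gives the lower bound.

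## Appendix B. Proof of Lemma 2.3

By symmetry assume $c_->0$. The function $\delta(t)=(1+|t|)^{1-\gamma}/(1+\gamma)$ is $1$-Lipschitz; put $\delta(\zeta)=\delta(|\zeta|)$. Let
$$G=\{t+i\tau:\ |\tau|\le\delta(t)/8,\ t\le\delta(t)/8\},$$
a neighborhood of $\mathbb R_-$. We first show that
$$\int_G|F|^2e^{-2\Phi}\delta^{-1}dA<\infty.\tag{B.1}$$

Let $c_+>0$. In each half-plane write $\Phi=\operatorname{Re}H$. Then $Fe^{-H}$ grows at most polynomially and has $L^2$ boundary values, so it belongs to $H^2$. The integral in (B.1) is bounded by the squared $L^2$ norm of its nontangential maximal function.

If $c_+=0$, write $\Phi=\operatorname{Re}H$ off $\mathbb R_-$. The same argument applies to $v^{1/2}(Fe^{-H})(v^2)$ in $\operatorname{Re}v>0$. Indeed, for $t<-1$ the square root maps the points $t+i\tau\in G$ into cones of fixed aperture with vertices $\pm i|t|^{1/2}$.

Let $l$ be a large integer and let $R\to\infty$. Put
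$$B_R=(1+\sqrt{\zeta/R})^{-2l},\qquad\beta_R=(1+|\zeta|^2/R^2)^{-l/2}.$$
The function $B_R$ is holomorphic off $\mathbb R_-$, and $|B_R|\asymp\beta_R$. Choose a smooth $\chi$, supported in $G$ and equal to $1$ near $\mathbb R_-$, with $|\nabla\chi|\lesssim1/\delta$. Let
$$T=F\cdot\big(\chi\beta_R+(1-\chi)B_R\big).$$
Then $T\to F$ in norm and locally uniformly. Also $|\bar\partial T|\le\eta_R\delta^{-1}\beta_R|F|\mathbf 1_G$, where the functions $\eta_R$ are uniformly bounded and tend to zero pointwise.

Let $\lambda_R$ be the uniform probability measure on $[-2R,-R]$, and let $a=\min(1,\delta\nu/3)\mathbf 1_{\mathbb R_-}$. For a large fixed $R_0$ put
$$\widetilde\Phi=\Phi+\Psi_{a,1/2}+\tfrac{1-\gamma}2U_{\lambda_{R_0}}-l\,(U_{\lambda_R}-\log R).$$
For large $R$, each of the last three terms removes at most $\nu/3$ from the Riesz measure. So $\widetilde\Phi$ is subharmonic, and by Lemma A.3, $\Delta\widetilde\Phi\ge c\delta^{-2}$ on $G$. Uniformly in $R$, we have $e^{-2\widetilde\Phi}\asymp e^{-2\Phi}\delta^{-1}\beta_R^{-2}$.

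Lemma A.1 gives a solution of $\bar\partial u=\bar\partial T$ with
$$\int|u|^2e^{-2\Phi}\delta^{-1}\beta_R^{-2}\,dA\lesssim\int_G\eta_R^2|F|^2e^{-2\Phi}\delta^{-1}dA .$$
The right side tends to zero by (B.1). Lemma A.2 with $r=\delta/4$ gives $\|u\|\to0$. So the entire functions $F_R=T-u$ converge to $F$ in norm and locally uniformly.

Finally, $\int|F_R|^2e^{-2\Phi}(1+|\zeta|)^{2l-C}dA<\infty$, where $C$ is independent of $l$. For large $l$, the pointwise part of Lemma A.2 gives the required decay.

## Appendix C. Proof of Lemma 4.2

We work on the circle. By Vitali's lemma, there are disjoint exceptional intervals $I'$ such that every exceptional $I$ meets some $I'$ with $|I|\le2|I'|$.

If $d(t)>K$, then $t\in9I'$ and $\delta(t)\le4|I'|$ for one of these intervals. So $\log(d(t)/K)\le\log(N|I'|)$, and
$$\int\log(d/K)\,dt\le180\int_{\bigcup I'}b\,dt,\qquad\Big|\bigcup I'\Big|\le\frac{20\|b\|_{L^1}}{\log K}.$$
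The right side of the first inequality therefore tends to zero as $K\to\infty$, uniformly in $N$.

For $i\ge1$ let $s_i=2^iK/N$. Let $\eta_i$ be the indicator of $\{\delta>s_i\}$, convolved with an even bump function of radius $s_i/4$. Then $\eta_i=1$ where $\delta\ge2s_i$, and $\eta_i=0$ where $\delta\le\frac34s_i$. The finite sum $D=\sum\eta_i$ satisfies
$$|D-\log_2(d/K)|\le2,\qquad D\lesssim\log(d/K).$$
Let $\Lambda$ be the Poisson integral of $D$, extended evenly in $\tau$. This gives (a).

The upper bound in (b) follows from $D(s)\le D(t)+C+\log_2(1+|s-t|/\delta(t))$. For the lower bound, note that when $|\tau|\le\delta(t)/2$ the Poisson kernel gives mass at least $\frac12$ to $|s-t|\le\delta(t)/2$.

The normal derivative of the Poisson integral of $\eta_i$ is
$$\frac1\pi\,\mathrm{p.v.}\!\int\frac{\eta_i(s)-\eta_i(t)}{(s-t)^2}\,ds .$$
It is at most $C/s_i$, and it is nonpositive where $\eta_i(t)=1$. Summing over the $i$ with $2s_i>\delta(t)$, we obtain $\Delta\Lambda\le C\delta(t)^{-1}dt$.

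Let $E=\{t:\sigma(t)\ge d(t)^{-1/2}\}$. Off $E$ we have $b>\frac12\log d$. So (4.1) and Chebyshev's inequality show that, for large $K$, the set $E$ fills at least half of each interval $|s-t|<\delta(t)/4$. Put
$$v=-m\Lambda-C_1\Psi_{1,1/16}+C_2\Psi_{\mathbf 1_E,1/2}.$$
By Lemma A.3, we can choose first $C_1$ and then $C_2$, depending only on $m$, so that
$$\Delta v\ge\delta^{-2}\mathbf 1_{\{|\tau|\le\delta/8\}}\,dt\,d\tau-2\pi C_2\mathbf 1_E\,\delta^{-1}dt .$$
On $E$ we have $n\sigma\delta\ge\frac12K^{1/2}\ge C_2$. So the negative term is absorbed by $\Delta(nU)=2\pi n\sigma\,dt$.

The function $v$ is even and periodic, and hence is a continuous function of $z$. Put $\widetilde\Phi=nU+\sum v$. It is subharmonic off the endpoints of the bands, which are removable by continuity. It satisfies (c) and (d).

## Appendix D. Potentials with some smoothness

*Lipschitz potentials.* Let $L$ be a Lipschitz constant of $V$ near $S$. For small real $h$ and $x\in S$, (1.1) gives
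$$2U(x+h)\le V(x+h)\le2U(x)+L|h|.$$
By the domination principle, $2U(z+h)\le2U(z)+L|h|$ for all $z$. So $U$ is Lipschitz on $\mathbb R$, and $|\operatorname{Re}g'|\le L/2$. Also $g'=O(1/z)$ at infinity. By M. Riesz's theorem, $\operatorname{Im}g'$ is bounded in $L^p$ on horizontal lines for $1<p<\infty$. This proves (A).

*Hölder derivatives.* Assume (A) and (B). On $S$ we have $g'_++g'_-=V'$. So if $V\in C^{1,\beta}$ near an interior point, Privalov's theorem shows that $\rho$ is Hölder continuous there.

Now let $V\in C^{1,\beta}$, with $\frac12<\beta<1$, near a right endpoint $e=0$. Put $v=V'-V'(0)$ and $u=(g'-V'(0)/2)/\sqrt z$. The jump of $u$ on $x<0$ is $v/(i|x|^{1/2})$, which is of class $C^{\beta-1/2}$ and vanishes at $0$. Hence $u$ is a function Hölder continuous up to the cut, plus at most a simple pole at $0$. A pole would make either $\rho$ or $\varphi$ negative, so there is none. Therefore the function
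$$h=\frac{2\pi\rho}{|x|^{1/2}}=-2\operatorname{Re}u_+\quad(x<0),\qquad h=\frac{\varphi'}{x^{1/2}}=\frac v{x^{1/2}}-2u\quad(x>0)$$
is Hölder continuous across $0$. On both sides, $\frac43|w|^{3/2}=\big|\int_0^xh(s)|s|^{1/2}ds\big|$. At a square-root edge $h(0)>0$, so $w\in C^{1,\beta-1/2}$ and $w'(0)>0$.

## References

[ADY] A. I. Aptekarev, S. A. Denisov, M. L. Yattselev, Strong asymptotics of multiple orthogonal polynomials for Angelesco systems. Part I, arXiv:2404.14391.

[Ber] R. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, Amer. J. Math. 131 (2009).

[BEY] P. Bourgade, L. Erdős, H.-T. Yau, Edge universality of beta ensembles, Comm. Math. Phys. 332 (2014).

[BI] P. Bleher, A. Its, Semiclassical asymptotics of orthogonal polynomials, Riemann-Hilbert problem, and universality in the matrix model, Ann. of Math. 150 (1999).

[BI2] P. Bleher, A. Its, Double scaling limit in the random matrix model: the Riemann-Hilbert approach, Comm. Pure Appl. Math. 56 (2003).

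[CK] T. Claeys, A. B. J. Kuijlaars, Universality of the double scaling limit in random matrix models, Comm. Pure Appl. Math. 59 (2006).

[CV] T. Claeys, M. Vanlessen, Universality of a double scaling limit near singular edge points in random matrix models, Comm. Math. Phys. 273 (2007).

[CW] J. Cronvall, A. Wennman, A direct approach to soft and hard edge universality for random normal matrices, arXiv:2511.18628.

[DKM] P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, J. Approx. Theory 95 (1998).

[DKMVZ] P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides, X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, Comm. Pure Appl. Math. 52 (1999).

[DY] S. A. Denisov, M. L. Yattselev, Asymptotics of polynomials orthogonal on an interval with varying weights, arXiv:2608.05236.

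[FIK] A. S. Fokas, A. R. Its, A. V. Kitaev, The isomonodromy approach to matrix models in 2D quantum gravity, Comm. Math. Phys. 147 (1992).

[Hör] L. Hörmander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, Acta Math. 113 (1965).

[HW] H. Hedenmalm, A. Wennman, Riemann-Hilbert hierarchies for hard edge planar orthogonal polynomials, arXiv:2008.02682.

[KM] A. B. J. Kuijlaars, M. Y. Mo, The global parametrix in the Riemann-Hilbert steepest descent analysis for orthogonal polynomials, Comput. Methods Funct. Theory 11 (2011).

[Koo] P. Koosis, *The Logarithmic Integral I*, Cambridge Univ. Press, 1988.

[LL1] E. Levin, D. S. Lubinsky, Universality limits in the bulk for varying measures, Adv. Math. 219 (2008).

[LL2] E. Levin, D. S. Lubinsky, Universality in measure in the bulk for varying weights, Michigan Math. J. 65 (2016).

[LL3] E. Levin, D. S. Lubinsky, *Bounds and Asymptotics for Orthogonal Polynomials for Varying Weights*, Springer, 2018.

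[Lub] D. S. Lubinsky, Universality limits in the bulk for arbitrary measures on compact sets, J. Anal. Math. 106 (2008).

[MM] K. T.-R. McLaughlin, P. D. Miller, The $\bar\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights, Int. Math. Res. Not. (2008), arXiv:0805.1980.

[PS] L. Pastur, M. Shcherbina, Bulk universality and related properties of Hermitian matrix models, J. Stat. Phys. 130 (2008).

[ST] E. B. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.

[Tot] V. Totik, *Weighted Approximation with Varying Weight*, Lecture Notes in Math. 1569, Springer, 1994.

[Wid] H. Widom, Extremal polynomials associated with a system of curves in the complex plane, Adv. Math. 3 (1969).
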